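# Short geodesics and the optimal Cheeger–Gromov bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** The von Neumann ρ-invariants of all regular covers of a closed 3-manifold $M$ are bounded, and Cha gave a bound linear in the number of tetrahedra. We study the least bound $C(M)$. We give a formula for every ρ-invariant of a closed hyperbolic 3-manifold, with error at most a universal constant times the volume. It involves only the complex lengths of the short geodesics and their orders in the deck group. Using the analogous formula for Dehn fillings, we prove that $C(M)$ is not computable, even for hyperbolic manifolds or for zero surgeries on knots. We also show that finite covers do not determine it.

## 1. Introduction and main results

Let $M$ be a closed 3-manifold and $\phi\colon\pi_1(M)\to G$ a homomorphism. We write $\rho(M,\phi)$ for the $L^2$ ρ-invariant of Cheeger and Gromov. They proved in [CG85] that
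$$C(M)=\sup_\phi|\rho(M,\phi)|$$
is finite, where $G$ ranges over all groups. We call $C(M)$ the *optimal Cheeger–Gromov bound*. We also consider the one-sided bound $C^+(M)=\sup_\phi\rho(M,\phi)$, and the versions $C_{\rm fin}(M)$ and $C^+_{\rm fin}(M)$ in which $G$ is required to be finite.

Manifolds are compact and oriented. The constants implied by $O(\cdot)$ are universal; in particular they never depend on $\phi$.

### 1.1. Background and motivation

Since the work of Cochran and Teichner [CT07], bounds for $C(M)$ have been a standard tool in knot concordance. Cha [Cha16] asked for a topological understanding of this quantity, and in particular for its size when $M$ is the zero surgery on a given knot. He proved that $C(M)$ is at most an explicit constant times the number of tetrahedra of $M$. Linear bounds are now known in all dimensions [LW24, CL24].

These estimates have the right order of growth in the worst case. They leave open what happens for an individual manifold.

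**Question 1.1.** How does $\rho(M,\phi)$ depend on $\phi$? Can $C(M)$ be determined from a description of $M$?

### 1.2. Main result on hyperbolic 3-manifolds

For a closed geodesic $\gamma$ with length $\ell$ and rotation angle $\theta$, put $z_\gamma=e^{-\ell+i\theta}$. For $|z|<1$, define
$$A(z)=\frac4\pi\sum_{m\ge1}\arg(1-z^m).$$

**Theorem 1.2.** *There are universal constants $\ell_0,c>0$ and a universal sign $\varepsilon$ with the following property. For every closed hyperbolic 3-manifold $M$ and every homomorphism $\phi$ of $\pi_1(M)$,*
$$\Big|\rho(M,\phi)-\varepsilon\sum_\gamma\Big(A(z_\gamma)-\frac1{d_\gamma}A(z_\gamma^{d_\gamma})\Big)\Big|\le c\cdot\operatorname{vol}(M).$$
*The sum is over the unoriented primitive closed geodesics shorter than $\ell_0$, and $d_\gamma$ is the order of $\phi(\gamma)$. The second term is omitted when $d_\gamma=\infty$.*

The sign $\varepsilon$ records only the conventions for $\rho$ and $\theta$. Thus, up to an error linear in the volume, $\rho(M,\phi)$ depends on $\phi$ only through the orders of the short geodesics.

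The closest earlier results treat one invariant at a time. Millson [Mil78] expressed the η-invariant by a regularized sum over all closed geodesics, and Lott [Lot99] studied the individual terms. Meyerhoff and Neumann [MN92] found the asymptotics of η under Dehn filling. Davies, Juhász, Lackenby and Tomašev [DJLT24] estimated the signature of a hyperbolic knot up to a multiple of the volume, with corrections from short geodesics. The new feature of Theorem 1.2 is that the error is uniform over all regular covers, finite or infinite.

### 1.3. Applications to the optimal bound

Theorem 1.2 reduces the determination of $C(M)$, up to the volume, to a question in group theory: which patterns of orders occur? This question turns out to be undecidable, and so the second part of Question 1.1 has a negative answer.

**Theorem 1.3.**

1. *There is $\lambda>1$ such that no algorithm, given a triangulated closed hyperbolic 3-manifold $M$, returns a rational number $x$ with $C(M)\le x\le\lambda C(M)$. The same holds for $C_{\rm fin}$.*
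2. *For no $\lambda$ is there an algorithm which, given such an $M$, returns $x$ with $C^+(M)\le x\le\lambda(C^+(M)+1)$.*

**Theorem 1.4.** *Let $M_K$ be the zero surgery on a knot $K\subset S^3$. No algorithm computes $C(M_K)$ from a diagram of $K$, even up to a bounded additive error.*

The same construction shows that infinite covers are essential in the Cheeger–Gromov theorem.

**Theorem 1.5.** *There are sequences $M_n$ and $M'_n$ of closed hyperbolic 3-manifolds of bounded volume such that $C(M_n)-C_{\rm fin}(M_n)\to\infty$, and such that $C^+(M'_n)\to\infty$ while $C^+_{\rm fin}(M'_n)$ stays bounded.*

The idea of letting a large signature decide whether a curve survives in a quotient comes from [CT07]. Cha's explicit bound makes it effective. For the undecidability of a different $L^2$-invariant problem, see [Gra15].

These results fall short of the main open problem in the subject, Gromov's conjecture that null-cobordisms of linear volume exist (see [CDMW18, MW23]). We make no progress on it. We also do not know whether Theorem 1.3(1) holds for every $\lambda$.

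**Organization of the paper.** In Section 2 we localize ρ-invariants at the cores of a Dehn filling. In Section 3 we compute the local terms and prove Theorem 1.2. In Section 4 we prove Theorems 1.3–1.5.

## 2. Localization at the cores of a Dehn filling

### 2.1. Properties of the ρ-invariant

A space is *over $G$* if it has a given map to $BG$. For a disconnected manifold, $\rho$ is the sum over the components. We use the following known facts.

**(R1)** The invariant $\rho(M,\phi)$ does not change when $\phi$ is composed with an injection. If $M=\partial W$ over $G$, then $\rho(M,\phi)=\operatorname{sign}^{(2)}_GW-\operatorname{sign}W$ [Cha16, §2.1].

**(R2)** If $M$ is obtained by gluing $t$ tetrahedra along their faces, then $C(M)\le209139840\,t$ [Cha16, Corollary 1.11].

**(R3)** If $\phi$ is onto a group of finite order $N$ and $M'$ is the associated cover, then
$$\rho(M,\mathrm{id})=\rho(M,\phi)+\tfrac1N\rho(M',\mathrm{id}).$$
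This follows at once from the definition by η-invariants in [CG85].

**(R4)** Up to a sign fixed by the orientation convention, $\rho(L(p,q),\mathrm{id})=4s(q,p)$, where
$$s(q,p)=\frac1{4p}\sum_{j=1}^{p-1}\cot\frac{\pi j}p\cot\frac{\pi jq}p$$
is the Dedekind sum [APS75, Proposition 2.12]. We have $4s(1,n)=\frac n3+\frac2{3n}-1$.

We also need a crude form of Wall's non-additivity theorem [Wal69].

**Lemma 2.1.** *Let $Y_1,Y_2,Y_3$ be 3-manifolds with the same oriented boundary $\Sigma$, a union of $k$ tori. Suppose they are over $\Gamma$ by maps which agree on $\Sigma$. Then*
$$|\rho(Y_1\cup-Y_3)-\rho(Y_1\cup-Y_2)-\rho(Y_2\cup-Y_3)|\le12k.$$

*Proof.* Let $H$ be a hexagon. Form $W$ by attaching the three manifolds $Y_i\times I$ to $\Sigma\times H$ along alternate sides of $H$. Then $W$ is over $\Gamma$, and by (R1) the quantity to be estimated is its signature defect.

Consider homology with coefficients in $\mathbb C$ or in the von Neumann algebra $\mathcal N\Gamma$. The images of $H_2(Y_i)$ and $H_2(\Sigma)$ in $H_2(W)$ come from $\partial W$, so they lie in the radical of the intersection form. By the Mayer–Vietoris sequence, the quotient of $H_2(W)$ by these images embeds in $H_1(\Sigma)^3$. This has dimension at most $6k$, since $\Sigma$ has a cell structure with $2k$ edges. Hence both signatures have absolute value at most $6k$. ∎

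### 2.2. A universal cap for the torus

Baumslag, Dyer and Heller [BDH80, Theorem 5.5] constructed a functor $\mathcal A$ from groups to acyclic groups, with natural injections $G\to\mathcal A(G)$. Cha used it to find one 4-manifold which serves for all $\phi$. We use his idea one dimension lower.

Fix an oriented torus $T$ and a basis $\sigma,h$ of $\pi_1(T)=\mathbb Z^2$. Since $\Omega_2(B\mathcal A(\mathbb Z^2))=0$, the torus bounds a connected 3-manifold $Z$ over $\mathcal A(\mathbb Z^2)$. We fix $Z$ once and for all.

A *slope* is a primitive vector $v\in\mathbb Z^2$, taken up to sign. Let $V_v$ be the solid torus with oriented boundary $T$ and meridian $v$. For $1\le d\le\infty$, let $C_d$ be the cyclic quotient of $\pi_1(V_v)$ of order $d$. Applying $\mathcal A$ to the map $\mathbb Z^2\to C_d$ makes $Z$ a manifold over $\mathcal A(C_d)$. By naturality, this structure extends over $V_v$.

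**Definition 2.2.** The *local term* $D(v,d)$ is the ρ-invariant of $Z\cup-V_v$ over $\mathcal A(C_d)$.

A *marking* of an oriented torus is an orientation-preserving identification with $T$. Suppose $X$ is a connected 3-manifold whose boundary consists of $k$ marked tori. We write $\widehat X$ for the result of attaching a copy of $-Z$ to each of them.

**Proposition 2.3.** *Let $M$ be the Dehn filling of $X$ along slopes $v_1,\dots,v_k$, and let $\phi\colon\pi_1(M)\to G$. Let $d_i$ be the order of the image of the $i$th core. Then*
$$\Big|\rho(M,\phi)-\sum_iD(v_i,d_i)\Big|\le C(\widehat X)+12k.$$

*Proof.* After choosing base paths, the image of $\pi_1(V_{v_i})$ in $G$ is a copy of $C_{d_i}$. Let $\Gamma$ be obtained from $G$ by amalgamating with $\mathcal A(C_{d_i})$ along this subgroup, for each $i$. Then $G$ and all the $\mathcal A(C_{d_i})$ inject into $\Gamma$.

Now $M$ and the $k$ copies of $Z$ are over $\Gamma$. The maps are homotopic on the tori, so we may assume they agree there. Apply Lemma 2.1 with $Y_1=X$, $Y_2=\bigsqcup Z$ and $Y_3=\bigsqcup V_{v_i}$. By (R1), $\rho(Y_1\cup-Y_3)=\rho(M,\phi)$ and $\rho(Y_2\cup-Y_3)=\sum D(v_i,d_i)$. The remaining term is a ρ-invariant of $\widehat X$. ∎

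The error in Proposition 2.3 is independent of the slopes and of $\phi$.

### 2.3. Estimating the error

**Lemma 2.4.** *If the entries of $g\in SL_2(\mathbb Z)$ have absolute value at most $b$, then $D(gv,d)=D(v,d)+O(b)$.*

*Proof.* Let $Z_g$ be $Z$ with its boundary remarked so that $Z_g\cup-V_v\cong Z\cup-V_{gv}$. Apply Lemma 2.1 to $Z_g$, $Z$ and $V_v$ over $\mathcal A(C_d)$. The difference in question is then at most $C(Z_g\cup-Z)+12$.

By the Euclidean algorithm, $g$ is a word of length $O(b)$ in fixed generators of $SL_2(\mathbb Z)$. Stacking fixed triangulations of their mapping cylinders, we triangulate $Z_g\cup-Z$ with $O(b)$ tetrahedra. Now use (R2). ∎

**Lemma 2.5.** *Every oriented triangulated torus has a marking, called* adapted, *in which $\sigma$ and $h$ are simple edge loops, such that the following holds. If $X$ is triangulated with $t$ tetrahedra and its boundary tori have adapted markings, then $C(\widehat X)+12k=O(t)$.*

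*Proof.* Suppose the torus has $f$ triangles. Choose a maximal tree in the dual graph, delete the edges it crosses, and repeatedly delete edges with a free end. What remains is a spine whose complement is an open disk. It is a subdivided theta graph or figure eight.

Choose a marking which takes this spine to a standard spine of the same type in $T$, containing $\sigma$ and $h$ as simple loops. For each of the two types, fix a triangulation of $Z$ whose boundary contains the standard spine.

Join the given triangulation to that of $\partial Z$ by a copy of $T\times I$. To triangulate it, cone the boundary of each 2-cell $(\text{edge of the spine})\times I$, and then cone the boundary of the remaining 3-cell. This uses $O(f)$ tetrahedra. So $\widehat X$ is glued from $O(t)$ tetrahedra, and (R2) applies. ∎

## 3. Computation of the local terms

Put $E(v)=D(v,\infty)$. We compute $D$ by applying Proposition 2.3 to Seifert fibered manifolds.

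Let $X_j$ be the product of $S^1$ with a torus with $j$ holes. Mark its boundary so that $h$ is the $S^1$ factor and $\sigma$ is the boundary of a hole. We use only $j=1,2$. If $X_j$ is filled along slopes different from $h$, the result is an aspherical Seifert fibered manifold, in which the cores have infinite order.

### 3.1. Twisting and covering

**Lemma 3.1.** *There is a real number $\alpha$ such that $E(\sigma+qh)=\alpha q+O(1)$.*

*Proof.* Filling $X_2$ along $\sigma+qh$ and $\sigma+q'h$ gives the same circle bundle as filling $X_1$ along $\sigma+(q+q')h$. Apply Proposition 2.3 to both descriptions, with $\phi=\mathrm{id}$. We obtain
$$E(\sigma+(q+q')h)=E(\sigma+qh)+E(\sigma+q'h)+O(1).$$
A function on $\mathbb Z$ which is additive up to a bounded error is at bounded distance from a linear function. ∎

For finite $d$, the kernel of $\mathbb Z^2\to C_d$ is the lattice $\Lambda=\mathbb Zv+d\mathbb Z^2$, which has index $d$.

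**Lemma 3.2.** *Let $\sigma',h'$ be a basis of $\Lambda$ with the same orientation as $\sigma,h$, whose coordinates have absolute value at most $2d$. Write $v=p'\sigma'+q'h'$ and put $v'=p'\sigma+q'h$. Then*
$$D(v,d)=E(v)-\tfrac1dE(v')+O(1).$$

*Proof.* By Cramer's rule, two bases of $\Lambda$ with coordinates $O(d)$ differ by a matrix with entries $O(d)$. By Lemma 2.4, it therefore suffices to prove the formula for one correctly oriented basis with coordinates $O(d)$.

If $v=h$, use the basis $d\sigma,h$. Then $D(v,d)$, $E(v)$ and $E(v')$ are ρ-invariants of the fixed manifold $Z\cup-V_h$, so they are bounded.

Otherwise, let $M$ be the filling of $X_1$ along $v$. We have $\pi_1(X_1)=F(a,b)\times\langle h\rangle$ with $\sigma=[a,b]$. Let $x,y$ generate the Heisenberg group over $\mathbb Z/d$, and identify $C_d$ with its center $\langle[x,y]\rangle$. Suppose $\mathbb Z^2\to C_d$ sends $\sigma$ to $[x,y]^i$ and $h$ to $[x,y]^j$. Then
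$$a\mapsto x^i,\qquad b\mapsto y,\qquad h\mapsto[x,y]^j$$
defines a homomorphism $\phi$ of $\pi_1(M)$ under which the core has order $d$.

Let $N$ be the order of the image of $\phi$, and let $X'\subset M'$ be the associated covers of $X_1\subset M$. A fixed triangulation of $X_1$ lifts to one of $X'$ with $O(N)$ tetrahedra. The boundary of $X'$ consists of $N/d$ tori, each with fundamental group $\Lambda$ and with $O(d)$ edges.

Choose an adapted marking on one of these tori, and carry it to the others by deck transformations. Its basis curves are simple edge loops, so they have coordinates $O(d)$ in $\mathbb Z^2$. Use this basis to define $v'$. Proposition 2.3 and Lemma 2.5 give
$$\rho(M,\mathrm{id})=E(v)+O(1),\qquad\rho(M,\phi)=D(v,d)+O(1),$$
$$\rho(M',\mathrm{id})=\tfrac NdE(v')+O(N).$$
Substitute these in (R3). ∎

### 3.2. Dedekind sums

**Proposition 3.3.** *There is a sign $\varepsilon_0$ such that, for coprime $p>0$ and $q$,*
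$$E(p\sigma+qh)=\varepsilon_0\Big(\frac q{3p}-4s(q,p)\Big)+O(1).$$

*Proof.* Let $v=p\sigma+qh$. The manifold $V_h\cup-V_v$ is the lens space $L(p,q)$. By (R4), its invariant for $\phi=\mathrm{id}$ is $-4\varepsilon_0s(q,p)$ for a fixed sign $\varepsilon_0$. By Proposition 2.3 with $X=V_h$, this equals $D(v,p)+O(1)$.

For $d=p$, the lattice $\Lambda$ has basis $p\sigma,h$, and then $v'=\sigma+qh$. Lemmas 3.1 and 3.2 give
$$E(p\sigma+qh)=\alpha\frac qp-4\varepsilon_0s(q,p)+O(1).$$

It remains to find $\alpha$. A fixed element of $SL_2(\mathbb Z)$ takes $n\sigma+h$ to $\sigma-nh$. By Lemma 2.4, $-\varepsilon_0n/3=-\alpha n+O(1)$ for all $n>0$. Hence $\alpha=\varepsilon_0/3$. ∎

Proposition 3.3 and Lemma 3.2 determine all the local terms up to a bounded error. The following case is the one needed in Section 4.

**Corollary 3.4.** *For all $n\in\mathbb Z$ and $1\le d\le\infty$,*
$$D(\sigma+nh,d)=\varepsilon_0\frac n3\Big(1-\frac1{d^2}\Big)+O(1).$$

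*Proof.* For $d=\infty$ this is Proposition 3.3. Otherwise write $n=n_0+dn_1$ with $0\le n_0<d$. Apply Lemma 3.2 to the basis $\sigma+n_0h,\ dh$, for which $v'=\sigma+n_1h$. ∎

We now express the answer in terms of a flat structure. A basis $\sigma,h$ of a lattice in $\mathbb C$ is *reduced* if $\sigma/h$ lies in the standard fundamental domain of the modular group.

**Proposition 3.5.** *Embed $\mathbb Z^2$ in $\mathbb C$ so that $\sigma,h$ is reduced. Extend a slope $v$ to a basis $v,w$ such that $\tau=w/v$ has positive imaginary part, and put $z=e^{2\pi i\tau}$. Then*
$$D(v,d)=\varepsilon_0\Big(A(z)-\frac1dA(z^d)\Big)+O(1),$$
*where the second term is omitted for $d=\infty$.*

*Proof.* In terms of the Dedekind eta function,
$$A(z)=\tfrac4\pi\operatorname{Im}\log\eta(\tau)-\tfrac13\operatorname{Re}\tau.$$
Normalize $h=1$ and put $\tau_0=\sigma$.

First let $d=\infty$. If $v=h$, both sides are bounded. Otherwise write $v=p\sigma+qh$ with $p>0$, and $w=a\sigma+bh$. Then $aq-bp=1$ and $\tau=(a\tau_0+b)/(p\tau_0+q)$. Dedekind's functional equation [Apo90, Chapter 3] says
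$$\log\eta(\tau)=\log\eta(\tau_0)+\pi i\Big(\frac{a+q}{12p}-s(q,p)\Big)+\frac12\log\big(-i(p\tau_0+q)\big).$$
The first and last terms on the right have bounded imaginary parts. Also
$$\tau=\frac ap-\frac1{p(p\tau_0+q)}=\frac ap+O(1).$$
Hence $A(z)=\frac q{3p}-4s(q,p)+O(1)$, and Proposition 3.3 gives the claim.

Now let $d$ be finite. The lattice $\Lambda$ has basis $v,dw$, with ratio $d\tau$. By Lemma 3.2, and the case $d=\infty$ applied to both $\mathbb Z^2$ and $\Lambda$, it suffices to check that a reduced basis $\sigma',h'$ of $\Lambda$ has coordinates at most $2d$.

Since $d$ and $d\tau_0$ lie in $\Lambda$, we have $|h'|\le d$ and $|\sigma'|\le d|\tau_0|$. If $h'$ is real, comparing $\sigma'$ with $\sigma'\pm d$ gives $|\operatorname{Re}\sigma'|\le d/2$. If $h'$ is not real, then $|\sigma'|\le d$. So each basis vector $x\tau_0+y$ has modulus at most $d|\tau_0|$ and real part at most $d$ in absolute value. It follows that $|x|\le2d/\sqrt3$ and $|y|\le d+|x|/2\le2d$. ∎

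### 3.3. Hyperbolic manifolds

*Proof of Theorem 1.2.* Fix a Margulis constant. Choose $\ell_0$ so that the Margulis tube about each geodesic shorter than $\ell_0$ has radius at least 2. From each such tube remove the concentric tube whose radius is smaller by 1, and let $X$ be what remains of $M$.

The manifold $X$ has uniformly bounded geometry. Its injectivity radius is bounded below, and its boundary tori are flat, have bounded principal curvatures, and have collars of width 1. By the standard net construction, $X$ has a triangulation with $t=O(\operatorname{vol}M)$ tetrahedra whose boundary edges have bounded length (see [Thu79, §5.11] and [KR11]). Proposition 2.3 and Lemma 2.5 give
$$\rho(M,\phi)=\sum_\gamma D(v_\gamma,d_\gamma)+O(t),$$
where $v_\gamma$ is the meridian of the tube about $\gamma$ in an adapted marking.

Consider one removed tube, of radius $R\ge1$, whose boundary has $f$ triangles. The boundary is the quotient of $\mathbb C$ by the lattice spanned by the meridian $2\pi\sinh R$ and by $\theta\sinh R+i\ell\cosh R$. Replace $\cosh R$ by $\sinh R$, which distorts lengths by a factor less than 2. The new lattice has $\tau=(\theta+i\ell)/2\pi$, so $e^{2\pi i\tau}=z_\gamma$.

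The shortest vector of this lattice is bounded below, and the adapted basis vectors have length $O(f)$. So the adapted basis differs from a reduced basis by a matrix with entries $O(f)$.

Reduced bases have the orientation required of a marking either for all tubes or for none. In the second case we conjugate the lattices, which changes the sign of $A$. Lemma 2.4 and Proposition 3.5 now give
$$D(v_\gamma,d_\gamma)=\varepsilon\Big(A(z_\gamma)-\frac1{d_\gamma}A(z_\gamma^{d_\gamma})\Big)+O(f)$$
for a universal sign $\varepsilon$. The numbers $f$ add up to at most $4t$. ∎

## 4. Uncomputability of the optimal bound

### 4.1. Testing relations by twisting

Let $L=L_1\cup\dots\cup L_r$ be a framed link in a closed 3-manifold $Y$, with meridians $m_i$ and longitudes $l_i$. Mark the boundary of its exterior $X$ by $h=l_i$ and $\sigma=\pm m_i$. Let $Y(n_1,\dots,n_r)$ be the filling along the slopes $\sigma+\varepsilon_0n_ih$.

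This is $\pm1/n_i$ surgery on $L_i$. The $i$th core is homotopic to $l_i$, and $m_i=l_i^{\pm n_i}$ in the fundamental group. In particular, *a homomorphism which kills $l_i$ also kills $m_i$.*

For a group element $x$, put $g(x)=1-\operatorname{ord}(x)^{-2}$. Thus $g(1)=0$, and $\frac34\le g(x)\le1$ for $x\ne1$.

**Lemma 4.1.** *From $(Y,L)$ one can compute a number $B$ such that, for all $n_i$ and all $\phi$,*
$$\Big|\rho(Y(n_1,\dots,n_r),\phi)-\sum_i\frac{n_i}3\,g(\phi(l_i))\Big|\le B.$$

*Proof.* By Proposition 2.3 and Corollary 3.4, the difference is at most $C(\widehat X)$ plus a universal constant times $r$. We can triangulate $\widehat X$, since $Z$ is fixed. Then (R2) bounds $C(\widehat X)$ effectively. ∎

From now on, $L=U\cup S\cup R_1\cup\dots\cup R_k$. The curves $R_j$ will impose relations, and $U$ will be a word to be tested. The curve $S$ makes the positive values of $\rho$ dominate the negative ones.

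Let $\Pi$ be the quotient of $\pi_1(Y\smallsetminus(U\cup S))$ by the normal closure of the $R_j$. For an even integer $n\ge16(B+k)$, put
$$M_n=Y(n,\,2kn,\,-2n,\dots,-2n),\qquad a_n=\tfrac23kn.$$

**Lemma 4.2.**

1. *Let $G$ be a group such that every homomorphism $\Pi\to G$ kills $l_U$. Then $|\rho(M_n,\phi)|\le a_n+\frac n{16}$ for all $\phi\colon\pi_1(M_n)\to G$.*
2. *Suppose a homomorphism $\pi_1(Y)\to G$ kills every $R_j$, and sends $U$ and $S$ to elements of order $2$ and $n$. Then $\rho(M_n,\phi)\ge a_n+\frac{3n}{16}$ for some $\phi\colon\pi_1(M_n)\to G$.*

*Proof.* By Lemma 4.1, $\rho(M_n,\phi)$ is within $B$ of
$$F=\frac n3\Big(g(\phi(l_U))+2k\,g(\phi(l_S))-2\sum_jg(\phi(l_{R_j}))\Big).$$

(1) Always $F\ge-a_n$. If some $l_{R_j}$ survives, then $F\le\frac n3(1+2k-\frac32)<a_n$. If all the $l_{R_j}$ die, then so do their meridians, and $\phi$ restricted to the exterior of $L$ factors through $\Pi$. Then $l_U$ dies, and again $F\le a_n$.

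(2) Restrict the given homomorphism to the exterior of $L$. It kills all the meridians, as well as $l_U^n$, $l_S^{2kn}$ and the $l_{R_j}$. So it extends to a homomorphism $\phi$ of $\pi_1(M_n)$. For this $\phi$ we have $F=a_n+\frac n4-\frac{2k}{3n}$. ∎

### 4.2. Hyperbolic manifolds

Fix a finitely presented group $Q=\langle x_1,\dots,x_a\mid r_1,\dots,r_b\rangle$. Let $Y$ be the connected sum of $a+2$ copies of $S^1\times S^2$, whose fundamental group is free on $x_1,\dots,x_a,e,y$. For a word $w$ in the $x_i$, put
$$u_w=e\,w\,e\,w^{-1}.$$
In the wreath product $\mathbb Z/2\wr Q$, with $e$ the generator of $\mathbb Z/2$, the element $u_w$ is trivial if $w=1$ in $Q$, and has order 2 otherwise.

Choose disjoint knots $U$ and $S$ representing $u_w$ and $y$. In their complement choose $k=b+3$ curves $R_j$. The first $b+1$ represent $r_1,\dots,r_b,e^2$ in $\pi_1(Y)$, and the last two are meridians of $U$ and $S$. Frame the link arbitrarily. Then
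$$\Pi=Q*\langle e\mid e^2\rangle*\langle y\rangle,$$
and $l_U$ represents $u_w$. Note that $k$ does not depend on $w$.

By Myers [Mye93], a nonempty link in a connected 3-manifold with torus boundary is homotopic to a link with hyperbolic exterior. Apply this to $\bigcup R_j$ in the exterior of $U\cup S$. It does not change $\Pi$, so we may assume that $L$ is hyperbolic. By Thurston's Dehn surgery theorem, both $M_n$ and
$$M'_n=Y(n,-2n,-2n,\dots,-2n)$$
are hyperbolic for large $n$, with volume less than that of $Y\smallsetminus L$.

Hyperbolicity is decidable (see [AFW15]). So a search produces from $w$ such a link, and arbitrarily large such $n$.

*Proof of Theorem 1.3.* (1) Take $Q$ with unsolvable word problem. If $w=1$ in $Q$, then $l_U=1$ in $\Pi$, and Lemma 4.2(1) gives
$$C(M_n)\le a_n+\tfrac n{16}.$$
If $w\ne1$, apply Lemma 4.2(2) to the map $\pi_1(Y)\to(\mathbb Z/2\wr Q)\times\mathbb Z/n$ which sends $y$ to a generator of $\mathbb Z/n$. This gives
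$$C(M_n)\ge a_n+\tfrac{3n}{16}.$$
The ratio of the two bounds is $(32k+9)/(32k+3)$. For any smaller $\lambda$, an algorithm as in the statement would solve the word problem in $Q$.

For $C_{\rm fin}$, take a finitely presented $Q$ in which it is undecidable whether a word dies in every finite quotient. Such a group exists by Slobodskoĭ [Slo81]; see also [BW15]. If $w$ dies in every finite quotient, Lemma 4.2(1) applies to every finite $G$. If $w$ survives in a finite quotient $\overline Q$, Lemma 4.2(2) applies to the finite group $(\mathbb Z/2\wr\overline Q)\times\mathbb Z/n$. We conclude as before.

(2) Again let $Q$ have unsolvable word problem, and consider $M'_n$. Suppose $w=1$. If some $l_{R_j}$ survives, the sum in Lemma 4.1 is at most $\frac n3-\frac n2$. Otherwise $l_U$ dies, and the sum is at most 0. Hence $C^+(M'_n)\le B$.

If $w\ne1$, the map to $\mathbb Z/2\wr Q$ which kills $y$ gives $C^+(M'_n)\ge\frac n4-B$. Since $B$ is computable and independent of $n$, we can choose $n$ with $\frac n4-B>\lambda(B+1)$. An algorithm as in the statement would then decide whether $w=1$. ∎

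*Proof of Theorem 1.5.* Let $Q$ be Higman's infinite finitely presented group with no nontrivial finite quotient [Hig51], and fix $w\ne1$. The link $L$ is now fixed, so the volumes are bounded. Every homomorphism from $\Pi$ to a finite group kills $l_U$. The estimates above therefore give
$$C(M_n)-C_{\rm fin}(M_n)\ge\tfrac n8,\qquad C^+_{\rm fin}(M'_n)\le B,\qquad C^+(M'_n)\ge\tfrac n4-B.\qquad∎$$

### 4.3. Zero surgeries on knots

To obtain a knot in $S^3$, we need $L$ to be an unlink. So we can no longer use meridians of $U$ and $S$ among the $R_j$. Instead we split these meridians off as a direct factor.

*Proof of Theorem 1.4.* Fix $Q$ with unsolvable word problem.

**Step 1: the initial knot.** The group $\mathbb Z/2\wr Q$ is finitely generated and recursively presented, so it embeds in a finitely presented group [Hig61]. By the Adian–Rabin construction [Mil92, Lemma 3.6], a finitely presented group embeds in a finitely presented group which is normally generated by any chosen nontrivial element. Choosing a commutator, we obtain a finitely presented perfect group $P_0\supset\mathbb Z/2\wr Q$ which is normally generated by one element.

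Let $P=P_0\times(\mathbb Z^2\rtimes\mathbb Z)$, where the second factor is the group of the zero surgery on the trefoil. Let $y\in\mathbb Z^2$ be a basis vector. We have $H_1(P)=\mathbb Z$. Since $P_0$ is perfect, $P$ is normally generated by one element.

By González-Acuña [GA75], every finitely generated group which is normally generated by one element is a quotient of a knot group. Say $P$ is a quotient of the group of $J$. That group is in turn a quotient of $\pi_1(M_{K_0})$, where $K_0=J\#-J$.

Put $Y=M_{K_0}$. The surjection $\pi_1(S^3\smallsetminus K_0)\to P$ factors through $\pi_1(Y)$. Its kernel lies in the commutator subgroup and is normally generated by finitely many elements.

**Step 2: the link.** Given $w$, choose $U,S\subset S^3\smallsetminus K_0$ which map to $u_w$ and $y$ in $P$. After crossing changes which avoid $K_0$, they form an unlink in $S^3$. Put
$$\pi=\pi_1(S^3\smallsetminus(K_0\cup U\cup S)),$$
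and let $\kappa\colon\pi\to F(m_U,m_S)$ be the surjection to the unlink group obtained by forgetting $K_0$.

Choose generators $m_U,m_S,g_1,\dots,g_c$ of $\pi$ with $g_i\in\ker\kappa$. Choose finitely many $r'_j\in\ker\kappa$ whose images normally generate the kernel of $\pi_1(S^3\smallsetminus K_0)\to P$. Both choices are possible because any element can be moved into $\ker\kappa$ by multiplying it by a word in $m_U,m_S$.

Let $R_1,\dots,R_k$ represent the elements
$$r'_j,\qquad[m_U,g_i],\qquad[m_S,g_i].$$
These curves are null-homotopic in $S^3\smallsetminus(U\cup S)$. So crossing changes among them turn $L=U\cup S\cup\bigcup R_j$ into an unlink in $S^3$. The changes can be made along arcs which miss $K_0\cup U\cup S$, and then they preserve the conjugacy classes in $\pi$. All of this is effective.

Give $L$ the zero framing. Each component has linking number zero with $K_0$. Hence the surgery defining $M_n$ turns $K_0$ into a knot $K$ in $S^3$ and preserves its zero framing. Thus $M_n=M_K$, and a diagram of $K$ can be computed from $w$ and $n$.

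**Step 3: the test.** Let $\overline\pi$ be the quotient of $\pi$ by the $R_j$. The map $\kappa$ descends to $\overline\pi$. The subgroups $\langle g_1,\dots,g_c\rangle$ and $\langle m_U,m_S\rangle$ commute and generate $\overline\pi$. The map $\kappa$ kills the first and is injective on the second. Therefore
$$\overline\pi=\ker\kappa\times F(m_U,m_S).$$
Killing $m_U$ and $m_S$ identifies the first factor with $P$.

Since $U\cup S$ is an unlink, $l_U$ lies in $\ker\kappa$, where it corresponds to $u_w$. The group $\Pi$ is a quotient of $\overline\pi$. So if $w=1$ in $Q$, then $l_U=1$ in $\Pi$, and Lemma 4.2(1) gives $C(M_K)\le a_n+\frac n{16}$.

If $w\ne1$, apply Lemma 4.2(2) to
$$\pi_1(Y)\to P\to P_0\times\big((\mathbb Z/n)^2\rtimes\mathbb Z\big).$$
This gives $C(M_K)\ge a_n+\frac{3n}{16}$.

The number $a_n$ is known, and we may take $n$ as large as we like. So an algorithm computing $C(M_K)$ up to a bounded error would solve the word problem in $Q$. ∎
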